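# The Planar $\Phi^4_4$ Field: Reflection Positivity and Logarithmic Sobolev Inequalities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the planar $\Phi^4$ theory on $\mathbb R^4$, with small negative coupling and without cutoffs, as a distribution with values in a tracial von Neumann algebra. It is an operator-norm limit of fields with quartic free Gibbs laws. We prove that it is Euclidean invariant, reflection positive, massive, interacting and asymptotically free. Although the potential is unbounded below, the free Langevin Dirichlet form of the field is closable and satisfies Gross's logarithmic Sobolev inequality, and its semigroup is hypercontractive.

## 1 Introduction

Hypercontractivity and logarithmic Sobolev inequalities arose in constructive quantum field theory [Gr]. Their standard proof, due to Bakry and Émery, rests on convexity of the potential. Chandra, Gordina and Peev [CGP] recently carried this proof over to free Langevin dynamics in finitely many variables, where a positive Hessian gives a modified logarithmic Sobolev inequality. Diez [D1, D2] draws spectral and structural consequences from the same hypothesis. The free Gibbs laws of field theory, which are the master fields of large matrix models [GG], lie outside this framework. They have infinitely many variables, their renormalised potentials are not convex, and their existence is part of the problem.

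This article treats the quartic master field in the critical dimension. Its formal action is
$$\operatorname{tr}\int_{\mathbb R^4}\Big(\tfrac12|\nabla\Phi|^2+\tfrac12\Phi^2-\tfrac\lambda4\Phi^4\Big)dx,\qquad\lambda>0 .$$
Write $x=(x^0,\vec x)$, let $\vec\Delta$ be the Laplacian in $\vec x$, and set
$$A=1-\Delta,\qquad \rho_T=e^{e^{-2T}\vec\Delta},\qquad C_T=\rho_TA^{-1},\qquad \beta=\frac1{4\pi^2},\qquad\lambda_t=\frac{\lambda}{1+\beta\lambda t}.$$
All our results hold for $0<\lambda\le\lambda_0$, where $\lambda_0$ is a universal constant.

For each cutoff $T\ge2$ we find a bare coupling $g_T=-\lambda_T+O(\lambda_T^{3/2})$, a real bare mass $m_T$, and a bounded self-adjoint field $\phi=\Phi^T$ in a fixed tracial von Neumann algebra $(\mathcal N,\tau)$. This field has a free Gibbs law: with $\xi=\phi+C_T(g_T\phi^3+m_T\phi)$, it solves the Schwinger–Dyson equations
$$\tau\big(\xi(x)\phi(x_1)\cdots\phi(x_n)\big)=\sum_{j=1}^nC_T(x-x_j)\,\tau\big(\phi(x_1)\cdots\phi(x_{j-1})\big)\,\tau\big(\phi(x_{j+1})\cdots\phi(x_n)\big)\tag{1.1}$$
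(Theorem 4.4). For every Schwartz function $f$, the smeared field $\Phi^T(f)$ converges in operator norm as $T\to\infty$, and the limit $\Phi$ is Euclidean covariant (Theorem 3.2).

Our principal result is that $\Phi$ is reflection positive. If $\theta$ is the reflection of $x^0$ and $Q$ is a polynomial in fields supported in $\{x^0\ge0\}$, then
$$\tau\big(\theta(Q)^*Q\big)\ge0$$
(Theorem 5.3). The field clusters exponentially (Theorem 5.4). It is not semicircular: for $f^r(x)=e^{3r}f(e^rx)$, its fourth free cumulant satisfies
$$\lim_{r\to\infty}r\,\kappa_4\big(\Phi(f_1^r),\dots,\Phi(f_4^r)\big)=4\pi^2\int\prod_{i=1}^4(-\Delta)^{-1}f_i\,dx$$
(Theorem 5.5). Thus $\Phi$ is an interacting four-dimensional field obeying the Osterwalder–Schrader axioms [OS], with cyclic symmetry in place of permutation symmetry. Finally, its free gradient $\nabla$ is closable, and
$$\operatorname{Ent}_\tau(b^*b)\le\big(2+O(\sqrt\lambda)\big)\|\nabla b\|^2$$
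(Theorem 6.1). This gives a hypercontractive Langevin semigroup for a critical model.

Planar $\Phi^4_4$ with negative coupling was first studied by 't Hooft [tH] and Rivasseau [Ri], who constructed its correlation functions by resumming planar diagrams; see also [PS]. To our knowledge, neither positivity of the resulting functional nor reflection positivity has been proved before. For the scalar model with negative coupling, Gawędzki and Kupiainen [GK] point out that reflection positivity may fail non-perturbatively. For positive coupling the scalar model is trivial [ADC]. On the dynamical side, Chandra, Hairer and Peev [CHP] construct local-in-time solutions of the subcritical noncommutative $\Phi^4_3$ equation.

The construction solves Polchinski's equation [Po] together with a free stochastic differential equation in the scale parameter. Similar schemes have been used for fermions [DFG, Du]. Our norms are modelled on [BrS] and [CHP]. The key estimate, that the free Laplacian is a small first-order operator on power series of large radius, is in the spirit of [GM]. The logarithmic Sobolev inequality follows the multiscale ideas of [BB, BBD] and the Brownian transport argument of [MS].

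The main difficulty is reflection positivity. The matrix integrals diverge, so there is no measure to inherit it from, and a local Schwinger–Dyson equation does not obviously give a Markov property. We reduce the problem to showing that an observable which is insensitive to all variations vanishing on $\{x^0=0\}$ is even. We then correct each odd variation of the noise to such a variation, at a cost that is small uniformly in the cutoff. A duality argument in Fock space finishes the proof.

Some limits of the result should be stated. The correlation functions are only cyclically symmetric, so we do not obtain a Wightman field with local commutativity. We do not identify our moments with the Borel sums of [tH, Ri], and we do not claim uniqueness for (1.1).

Section 2 fixes notation. Section 3 solves the flow equation, and Section 4 studies its linearisation and proves (1.1). Section 5 proves the Osterwalder–Schrader properties and non-triviality. Section 6 proves the functional inequalities.

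## 2 Notation

Constants implicit in $\lesssim$ and $O(\cdot)$ do not depend on $\lambda$, on $T\in[2,\infty]$, or on the scale $t$. We identify convolution operators with their kernels and write $\varphi(f)=\int f\varphi$. We often use
$$\lambda_s\le(1+|t-s|)\lambda_t,\qquad\int_t^\infty\lambda_s^2\,ds=\lambda_t/\beta .$$

### 2.1 Semicircular Noise

The facts in this subsection can be found in [BiS]. Let $S(h)$ be the semicircular system over $\mathfrak h=L^2(\mathbb R_+\times\mathbb R^4)$. It generates $(\mathcal N,\tau)$, with filtration $(\mathcal N_t)$. The space $L^2(\mathcal N)$ is the full Fock space, and we write $b=\sum_nb_n$ for the chaos expansion.

One has $\|b_n\|\le(n+1)\|b_n\|_2$. The product $b_nb_m'$ has components of orders $n+m-2k$, $k\geq0$, each of $L^2$-norm at most $\|b_n\|_2\|b'_m\|_2$. Hence
$$\|b\|_{\mathcal A}=2\sum_n100^n\|b_n\|_2$$
defines a Banach $*$-algebra $\mathcal A\subset\mathcal N$ whose norm dominates the operator norm. Euclidean motions and the sign change $S\mapsto-S$ act by automorphisms of $\mathcal N$ that are isometric on $\mathcal A$.

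Let $\mathcal N^e=\mathcal N\bar\otimes\mathcal N^{\rm op}$, with trace $\tau^e$. Put $\mathcal K=L^2(\mathcal N^e)$ and $\mathcal K_t=L^2(\mathcal N^e_t)$. We write $E_t$ for the conditional expectations onto both $\mathcal N_t$ and $\mathcal K_t$. We give $\mathcal K$ the outer $\mathcal N$-bimodule structure. This is left multiplication in $\mathcal N^e$, so it commutes with right multiplication by $\mathcal N^e$. A scalar function $k$ is identified with $k\,(1\otimes1)$.

Let $\sigma$ be the flip of $\mathcal K$. On $\mathcal K$-valued functions we use the symmetric bilinear pairings
$$(u,v)=\int\tau^e(uv),\qquad[u,v]=(\sigma u,v).$$
The second satisfies $[bub',v]=[u,b'vb]$ for $b,b'\in\mathcal N$.

The Malliavin derivative $D$ is the closed derivation into $\mathfrak h\otimes\mathcal K$ with $DS(h)=h$. It is bounded on $\mathcal A$, and $D^*D$ is the number operator. Its component $D_h$ commutes with $E_t$ when $h$ is supported in $[0,t]\times\mathbb R^4$. Its transpose $\delta$ is defined by $\tau(b\,\delta(a))=(Db,a)$. In Fock space,
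$$\delta\big(h\otimes(b\otimes b')\big)=b'\otimes h\otimes b .\tag{2.1}$$
The Itô integral of an adapted process $V$ is $\delta(\sigma V)$.

### 2.2 Scale Decomposition

Put $\chi(u)=(1+u+u^2/2)e^{-u}$, $s_t=(e^{2t}-1)^{-1}$ and $\rho_\infty=1$. For $t\le T-1$ let $C_t=\rho_T\chi(s_tA)A^{-1}$, so that $C_0=0$. On $[T-1,T]$ we interpolate linearly to $C_T=\rho_TA^{-1}$. Set $c_t=\partial_tC_t$ and $q_t=c_t^{1/2}$. Then
$$c_t=\rho_T\,e^{2t}s_t^4A^2e^{-s_tA}\qquad(t\le T-1).\tag{2.2}$$
On the last unit interval, $c_t$ is the integral of the right-hand side of (2.2) over $[T-1,\infty)$.

A multi-index $\alpha$ is *admissible at $t$* if either $t\le T-1$ and $|\alpha|\le3$, or $t>T-1$ and $\alpha=0$. Unless stated otherwise, sums and maxima run over admissible $\alpha$.

**Lemma 2.1 (Covariance Estimates).**

1. We have $|\partial^\alpha c_t(x)|\lesssim e^{(2+|\alpha|)t}e^{-e^t|x|/2}$. This holds for $|\alpha|\le8$ if $t\le T-1$, and for $\alpha=0$ otherwise.
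2. We have $\|c_tf\|_{L^1}\lesssim e^{-6t}\|A^2f\|_{L^1}$. The moments of $c_t$ of orders zero and two are $O(e^{-6t})$.
3. We have $\sup_p\int_0^T\sum_\alpha e^{(4-2|\alpha|)t}p^{2\alpha}\hat c_t(p)^2\,dt\lesssim1$.
4. For $s\geq t$, the function $b(t,s)=4\int c_tc_s+8c_t(0)\int c_s$ is $O(e^{-2(s-t)})$, and
$$\int_t^Tb(t,s)\,ds=\beta+O\big(e^{-2t}+e^{-2(T-t)}\big).$$

*Proof.* The kernel of $e^{-sA}$ is $(4\pi s)^{-2}e^{-s-|x|^2/4s}$. For $e^t\le3/2$ we use $s+|x|^2/4s\ge|x|$, and otherwise we use $s_t\asymp e^{-2t}$. This gives (1) for $t\le T-1$, since $\rho_T$ is a Gaussian probability measure at scale $e^{-T}$. For $t\ge T-1$, the density of $\rho_T$ bounds the right-hand side of (2.2) by a multiple of $e^{3T-t}e^{-e^T|x|/2}$. Integrating in $t$ completes (1).

Part (2) is read off from (2.2) and its Fourier transform.

In (3) and (4), the intervals $[0,1]$ and $[T-1,T]$ are handled by (1), which also gives the bound on $b$. For $1\le t\le T-1$ put $u=s_t(1+p^2)$. The integrand in (3) is then $O(u^4(1+u)^3e^{-2u})$, and $dt\le|du|/2u$. This proves (3).

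In (4), the second term of $b$ contributes $O(e^{-4t})$ by (2). The first contributes $4\int c_t\,(C_T-C_t)$. Replacing $\rho_T$ by $1$ changes this by $O(e^{-2(T-t)})$. Plancherel's theorem then gives
$$\frac{1+s_t}{4\pi^2}\int_{s_t}^\infty\Big(1-\frac{s_t}u\Big)\frac{d}{du}\big(1-\chi(u)\big)^2\,du=\beta+O(e^{-2t}).\qquad\square$$

Part (1) implies $\|\partial^\alpha q_t\|_{L^2\to L^2}\lesssim e^{(|\alpha|-1)t}$, for $|\alpha|\le4$ if $t\le T-1$ and for $\alpha=0$ otherwise.

A *field* at scale $t$ is a map $\varphi\colon\mathbb R^4\to\mathcal A$ with continuous admissible derivatives. We require it to be covariant under translations and coordinate reflections, and odd under $S\mapsto-S$. Its norm is
$$|\varphi|_t=\max_\alpha\sup_xe^{-(1+|\alpha|)t}\|\partial^\alpha\varphi(x)\|_{\mathcal A}.$$
For $s\le t$ we have $|\varphi|_t\le e^{-(t-s)}|\varphi|_s$. The semicircular field $X_t(x)=S\big(1_{s\le t}\,q_s(x-y)\big)$ has covariance $C_t$, so $|X_t|_t\lesssim1$.

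### 2.3 Kernels and Forces

A *kernel* of degree $n$ is a distribution $K$ on $(\mathbb R^4)^n$. Call $\alpha=(\alpha_1,\dots,\alpha_n)$ admissible if each $\alpha_j$ is. With $\varpi_t(x)=\exp(e^t\max_j|x_j|/10)$, put
$$|\psi|_{n,t}=\max_\alpha\sup_x\frac{|\partial^\alpha\psi(x)|}{e^{(n+|\alpha|)t}\varpi_t(x)},\qquad\|K\|_t=e^{-3t}\sup\big\{|K(\psi)|:\psi\in C_c^\infty,\ |\psi|_{n,t}\le1\big\}.$$
If $\|K\|_t<\infty$, the Hahn–Banach and Riesz theorems give measures $\nu_\alpha$ with
$$K(\psi)=\sum_\alpha\int\partial^\alpha\psi\,d\nu_\alpha,\qquad\sum_\alpha e^{(n+|\alpha|)t}\int\varpi_t\,d|\nu_\alpha|=e^{3t}\|K\|_t.\tag{2.3}$$
So $K$ extends, with the same bound, to Banach-valued functions whose admissible derivatives are continuous and polynomially bounded.

A *force* is a family $F=(F_n)_{n\text{ odd}}$ of kernels invariant under coordinate reflections. It acts on fields by
$$F[\varphi](x)=\sum_nF_n\big(\varphi(x+x_1)\cdots\varphi(x+x_n)\big),\qquad\|F[\varphi](x)\|_{\mathcal A}\le e^{3t}\sum_n\|F_n\|_t|\varphi|_t^n .$$

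The local kernels are $\mathsf V(\psi)=\psi(0,0,0)$, $\mathsf M(\psi)=\psi(0)$, and $\mathsf Z_0,\dots,\mathsf Z_3$. Here $\mathsf Z_\mu(\psi)$ is the symmetric second difference quotient of $\psi$ at $0$, in direction $\mu$ and with step $e^{-T}$. For $T=\infty$ it is $\partial_\mu^2\psi(0)$. Define
$$\mathsf g(F)=F_3(1),\qquad\mathsf m(F)=F_1(1),\qquad\mathsf z_\mu(F)=F_1\big((x^\mu)^2/2\big),$$
$$\mathsf RF=F-\mathsf g(F)\mathsf V-\mathsf m(F)\mathsf M-\mathsf z(F)\cdot\mathsf Z .$$
The norms $\|\mathsf V\|_t$, $e^{2t}\|\mathsf M\|_t$ and $\|\mathsf Z_\mu\|_t$ are $O(1)$. Also $|\mathsf g(F)|\le\|F_3\|_t$ and $e^{-2t}|\mathsf m(F)|+|\mathsf z(F)|\lesssim\|F_1\|_t$. In particular $\mathsf R$ is bounded at each scale.

**Lemma 2.2 (Power Counting).** For $t\le s$, uniformly in $n$,
$$\|(\mathsf RF)_n\|_t\lesssim e^{-\max(1,\,n-3)(s-t)}\|F_n\|_s .$$

*Proof.* We have $|\psi|_{n,s}\le e^{-n(s-t)}|\psi|_{n,t}$, and hence $\|K\|_t\le e^{-(n-3)(s-t)}\|K\|_s$. This settles the cases $n\ge5$ and $s\le t+1$.

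Let $n\in\{1,3\}$ and $s\ge t+1$, so that $t\le T-1$. By reflection invariance, $(\mathsf RF)_n$ annihilates the Taylor polynomial $\psi_0$ of $\psi$ of degree $3-n$. For $|\alpha|\le4-n$,
$$|\partial^\alpha(\psi-\psi_0)(x)|\lesssim|x|^{4-n-|\alpha|}e^{4t}\varpi_t(x)|\psi|_{n,t}\lesssim e^{-4(s-t)}e^{(n+|\alpha|)s}\varpi_s(x)|\psi|_{n,t}.$$
For larger $\alpha$ the last bound is immediate. Thus $|\psi-\psi_0|_{n,s}\lesssim e^{-4(s-t)}|\psi|_{n,t}$, which proves the claim. $\square$

## 3 The Flow Equation

### 3.1 The Commutative Flow

We first recall the classical scheme [BBD], as motivation only. Let $\mu$ have density proportional to $e^{-V}$ with respect to a Gaussian measure of covariance $C_T$. Integrating out the scales above $t$ produces an effective force $F_t$. It solves
$$\partial_tF_t=-\tfrac12\Delta_{c_t}F_t+dF_t\,(c_tF_t),\qquad F_T=\nabla V.$$
The solution of $d\phi_t=-c_tF_t(\phi_t)\,dt+dX_t$ has law $\mu$ at time $T$. If $\phi_T$ is a Lipschitz function of the noise, then $\mu$ inherits the Gaussian logarithmic Sobolev inequality. The usual obstacle is that Gaussian variables are unbounded. Semicircular variables are bounded, and this lets us work with convergent power series.

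### 3.2 The Free Flow

Define the force $B_t(F,G)$ by inserting $c_tG[\varphi]$ into one slot of $F$ and summing over the slots. Inserting $G_l$ into slot $j$ of $F_k$ gives the kernel $\psi\mapsto F_k(\tilde\psi)$ of degree $k+l-1$, where
$$\tilde\psi(x_1,\dots,x_k)=\int c_t(x_j-y)\,G_l\big(\psi(x_1,\dots,x_{j-1},y+\cdot\,,\dots,y+\cdot\,,x_{j+1},\dots,x_k)\big)\,dy .$$
Given fields $\phi_t$, define the reduced Laplacian by
$$(L_tF)_n(\psi)=\sum_{k\text{ even}}\ \sum_{i=1}^{n+1}F_{n+k+2}\Big(\psi(x_1,\dots,x_{i-1},x_{i+k+2},\dots)\,c_t(x_i-x_{i+k+1})\,\tau\big(\phi_t(x_{i+1})\cdots\phi_t(x_{i+k})\big)\Big).$$
It annihilates kernels of degree one, and $L_t\mathsf V=2c_t(0)\mathsf M$. The system to be solved is
$$\partial_tF_t=B_t(F_t,F_t)-L_tF_t,\qquad\phi_t=X_t-\int_0^tc_sY_s\,ds,\qquad Y_t=F_t[\phi_t].\tag{3.1}$$

Families indexed by $t$ are taken to be continuous (weakly, in the case of kernels), apart from a possible jump at $T-1$. For $\gamma\ge0$ and a radius $R\ge1$, put
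$$|||F|||_\gamma=\sum_nR^n\sup_t\frac{\|F_{t,n}\|_t}{\lambda_t^\gamma},\qquad|||F|||'_\gamma=\sum_n\frac{R^n}n\sup_t\frac{\|F_{t,n}\|_t}{\lambda_t^\gamma},\qquad(\mathcal IF)_t=-\int_t^T\mathsf RF_s\,ds .$$

**Lemma 3.1 (Operator Bounds).** Suppose that $\sup_t|\phi_t|_t\le R/2$. With constants independent of $R$,
$$|||B(F,G)|||'_{\gamma+\gamma'}\lesssim|||F|||_\gamma|||G|||_{\gamma'},\qquad|||LF|||'_\gamma\lesssim R^{-2}|||F|||_\gamma,\qquad|||\mathcal IF|||_\gamma\lesssim|||F|||'_\gamma .$$

*Proof.* Consider $\tilde\psi$. The weight of the argument of $\psi$ is at most $\varpi_t(x)\varpi_t(x_j-y)$ times the weight of the variables of $G_l$. Derivatives in $x_j$ fall on $c_t$, and $\int|\partial^{\alpha}c_t|\varpi_t\lesssim e^{(|\alpha|-2)t}$. Hence $|\tilde\psi|_{k,t}\lesssim\|G_l\|_t|\psi|_{k+l-1,t}$. There are $k\le k+l-1$ slots, so the first bound follows.

Lemma 2.1(1) gives
$$\|(L_tF)_n\|_t\lesssim(n+1)\sum_k(R/2)^k\|F_{n+k+2}\|_t,$$
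and summation gives the second bound. The third follows by integrating Lemma 2.2, since $\lambda_s\le\lambda_t$ for $s\geq t$. $\square$

Fix $R\ge2+2\sup_{T,t}|X_t|_t$ so large that $\mathcal IL$ has norm at most $1/2$. From now on constants may depend on $R$. The operator $\mathcal U=(1+\mathcal IL)^{-1}\mathcal I$ is bounded from $|||\cdot|||'_\gamma$ to $|||\cdot|||_\gamma$. It does not raise degrees, and it agrees with $\mathcal I$ in the top degree of its argument.

**Theorem 3.2 (Construction of the Field).** Let $\lambda$ be small and $T\in[2,\infty]$. Then (3.1) has a solution with $\phi_t$ adapted and self-adjoint, and with
$$F_t=g_t\mathsf V+m_t\mathsf M+z_t\cdot\mathsf Z+G_t .$$
The couplings $g_t,m_t,z_t$ are real, $g_0=-\lambda$, $m_0=0$, and
$$|g_t+\lambda_t|\lesssim\lambda_t^{3/2},\quad e^{-2t}|m_t|+|z_t|\lesssim\lambda_t,\quad|||G|||_{7/4}\lesssim1,\quad|\phi_t-X_t|_t\lesssim\lambda_t^{7/8}.\tag{3.2}$$
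If $T<\infty$, then $F_T=g_T\mathsf V+m_T\mathsf M$. For Schwartz $f$, set
$$\Phi^T(f)=\lim_{t\uparrow T}\phi_t(f)=X_T(f)-\int_0^TY_t(c_tf)\,dt.\tag{3.3}$$
Then $\|\Phi^T(f)\|_{\mathcal A}\lesssim\|A^2f\|_{L^1}$, and $\Phi^T(f)\to\Phi(f):=\Phi^\infty(f)$ in $\mathcal A$ as $T\to\infty$. The field $\Phi$ is covariant under all Euclidean motions.

*Proof.* **The fixed-point map.** The unknown is $y=(v,m,z,G,\zeta)$, with complex couplings and adapted fields $\zeta_t$. Its norm is
$$\|y\|=|||G|||_{13/8}+\sup_t\max\Big\{\frac{2|v_t|}{\lambda_t},\ \frac{|\dot v_t|}{\lambda_t^{13/8}},\ \frac{e^{-2t}|m_t|+|z_t|}{\lambda_t^{7/8}},\ |\zeta_t|_t\Big\}.$$
For $\|y\|<1$ put
$$g_t=-\lambda_t+v_t,\qquad\ell=m\mathsf M+z\cdot\mathsf Z,\qquad F=g\mathsf V+\ell+G,\qquad\phi=X+\zeta,$$
$$W=B(F,F),\qquad N=(1-L\,\mathcal U)W-2g_tc_t(0)\mathsf M .$$
Define $\Psi(y)=y'$ by $v'_t=g'_t+\lambda_t$ and
$$-\frac1{g'_t}=\frac1\lambda+\int_0^t\frac{\mathsf g(N_s)}{g_s^2}\,ds,\qquad m'_t=\int_0^t\mathsf m(N_s)\,ds,\qquad z'_t=-\int_t^T\mathsf z(N_s)\,ds,$$
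$$G'=\mathcal UW,\qquad\zeta'_t=-\int_0^tc_sF_s[\phi_s]\,ds .$$

**Direct bounds.** We have $|||F|||_{7/8}\lesssim1$. Lemma 3.1 therefore gives $|||G'|||_{7/4}\lesssim1$ and $|\mathsf m(N_s)|\lesssim e^{2s}\lambda_s$. Hence $|m'_t|\lesssim e^{2t}\lambda_t$. Also $|c_sF_s[\phi_s]|_s\lesssim\lambda_s^{7/8}$, so
$$|\zeta'_t|_t\lesssim\int_0^te^{-(t-s)}\lambda_s^{7/8}\,ds\lesssim\lambda_t^{7/8}.$$

**Marginal terms.** To estimate $\mathsf g(N)$ and $\mathsf z(N)$ we split $W$ into three parts.

The first part is $g^2B(\mathsf V,\mathsf V)$, where
$$B_s(\mathsf V,\mathsf V)(\psi)=\int c_s(x)\big(\psi(x,x,x,0,0)+\psi(0,x,x,x,0)+\psi(0,0,x,x,x)\big)\,dx .$$
By Lemma 3.1 it contributes $O(\lambda_t^2)$ to $\mathsf z(N_t)$. Of the twelve pairs of adjacent slots, four join $x$ to $0$ and eight join equal points. Thus $\mathsf g(L_tB_s(\mathsf V,\mathsf V))=b(t,s)$. Since $|g_s^2-g_t^2|\lesssim(s-t)\lambda_t^{21/8}$, the contribution to $\mathsf g(N_t)$ is
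$$\int_t^Tb(t,s)g_s^2\,ds=g_t^2\Big(\beta+O\big(e^{-2t}+e^{-2(T-t)}+\lambda_t^{5/8}\big)\Big).$$

The second part is $B(\ell,\ell)+B(\ell,g\mathsf V)+B(g\mathsf V,\ell)$. Put $e_s=\ell_s*c_s$. By Lemma 2.1(2),
$$|\mathsf m(e_s)|+|\mathsf z(e_s)|\lesssim\lambda_s^{7/8}e^{-4s}.$$
In degree one this part equals $\ell_s*e_s$, and $|\mathsf z(\ell_s*e_s)|\lesssim\lambda_s^{7/4}e^{-2s}$. In degree three it equals
$$K_s(\psi)=g_s\int e_s(x)\big(\psi(x,0,0)+\psi(0,x,0)+\psi(0,0,x)+\psi(x,x,x)\big)\,dx .$$
Hence $\mathsf g(K_s)=4g_s\mathsf m(e_s)$ and $\mathsf z(L_t\mathsf RK_s)=4g_sc_t(0)\mathsf z(e_s)$. Integrating the latter over $s\ge t$, we find that the second part contributes $O(\lambda_t^{15/8}e^{-4t})$ to $\mathsf g(N_t)$ and $O(\lambda_t^{7/4}e^{-2t})$ to $\mathsf z(N_t)$.

The third part consists of the terms containing $G$. It is bounded in $|||\cdot|||'_{5/2}$, so it contributes $O(\lambda_t^{5/2})$ to both quantities.

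Altogether,
$$|\mathsf z(N_t)|\lesssim\lambda_t^2+\lambda_t^{7/4}e^{-2t},\qquad\frac{\mathsf g(N_t)}{g_t^2}=\beta+O\big(\lambda_t^{1/2}+\lambda_t^{-1/8}e^{-2t}+e^{-2(T-t)}\big).$$
Integration gives $|z'_t|\lesssim\lambda_t$ and $-1/g'_t=\lambda_t^{-1}+O(\lambda_t^{-1/2})$. Therefore $|v'_t|\lesssim\lambda_t^{3/2}$ and $|\dot v'_t|\lesssim\lambda_t^{15/8}$.

**The fixed point.** We have shown that $\|\Psi(y)\|\lesssim\lambda^{1/8}$ on the unit ball. Take $\lambda$ so small that $\|\Psi(y)\|\le1/4$. The map $\Psi$ is bounded and its scalar evaluations are holomorphic in $y$. By Cauchy's estimate, $\Psi$ is a $1/3$-contraction of the closed ball of radius $1/4$.

At its fixed point, $N=B(F,F)-LF$ and $G=\mathcal IN$. Consequently
$$\partial_tF=\mathsf g(N)\mathsf V+\mathsf m(N)\mathsf M+\mathsf z(N)\cdot\mathsf Z+\mathsf RN=N .$$
So (3.1) and (3.2) hold, and $z_T=0$, $G_T=0$ if $T<\infty$.

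Call a kernel Hermitian if it is invariant under complex conjugation combined with reversal of its arguments. The closed set of data with real couplings, Hermitian kernels and self-adjoint fields is preserved by $\Psi$. When $T=\infty$, so is the closed set of rotation-covariant data. The fixed point therefore has these properties.

**Removal of the cutoff.** Fix $t$. The norms at scale $t$ do not depend on $T>t+1$, and $c_t$, $\mathsf Z$ and $X_t$ converge as $T\to\infty$ in the norms used above. Every series and integral defining $\Psi$ has a majorant independent of $T$. By dominated convergence and induction, each iterate $\Psi^k(0)$ converges, at each fixed scale and degree, to the corresponding iterate for $T=\infty$. These iterates lie within $3^{-k}$ of the fixed points, so the fixed points converge in the same sense.

Finally, $\|Y_t(c_tf)\|_{\mathcal A}\lesssim e^{-3t}\|A^2f\|_{L^1}$ by Lemma 2.1(2), and $\|X_T(f)\|_{\mathcal A}\lesssim\|A^{-1/2}f\|_{L^2}\lesssim\|A^2f\|_{L^1}$. The claims about (3.3) follow by dominated convergence. $\square$

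## 4 The Noncommutative Hessian Process

### 4.1 The Linearised Flow

For a $\mathcal K$-valued function $u$, define $H_tu$ by replacing one factor $\phi_t$ in $F_t[\phi_t]$ by $u$ and summing over the factors. The operator $H_t$ commutes with right multiplication by $\mathcal N^e$. Put
$$\|u\|_{(t)}=\sum_\alpha e^{-|\alpha|t}\|\partial^\alpha u\|_{L^2}.$$
We have $|||F|||_1\lesssim1$ and $|\phi_t|_t\le R/2$. So (2.3) and Minkowski's inequality give
$$\|H_tu\|_{L^2}\lesssim\lambda_te^{2t}\|u\|_{(t)}.\tag{4.1}$$
The same proof works with supremum norms in place of $L^2$-norms. It also allows any weight $\omega$ with $\omega(x+x')\le\varpi_t(x')\omega(x)$ on both sides.

**Lemma 4.1 (Martingale Property).** For Schwartz $k$, the element $Y_t(k)$ is the Itô integral over $[0,t]$ of the adapted process $V^k$ determined by $(V^k_s,u)=[k,H_sq_su]$. In particular, $Y_t(x)$ is a martingale.

*Proof.* Apply the free Itô formula [BiS] to $\phi_t(x+x_1)\cdots\phi_t(x+x_n)$ and its admissible derivatives. Pair the result with $F_{t,n}$ and sum over $n$. The series converge absolutely because $|\phi_t|_t\le R/2$. The Itô isometry allows us to exchange them, and the pairings, with the stochastic integral.

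The drift of $\phi_t$ gives $-B_t(F_t,F_t)[\phi_t]$. The Itô correction gives $(L_tF_t)[\phi_t]$, since the traces do not depend on $x$ and odd moments vanish. By (3.1), these two terms cancel $(\partial_tF_t)[\phi_t]$. What remains is the stated stochastic integral. $\square$

Let $\nabla$ be the derivation on polynomial expressions in the fields determined by $\nabla\Phi^T(f)=f\in L^2(\mathbb R^4;\mathcal K)$. For $T<\infty$ we also allow the variables $\phi_T(x)$, whose gradient is the Dirac mass at $x$, and integrals of their products against finite measures.

**Proposition 4.2 (Lipschitz Estimate and Controllability).** For $a\in\mathfrak h\otimes\mathcal K$, the equation
$$u_t=\int_0^t(q_sa_s-c_sH_su_s)\,ds\tag{4.2}$$
has a unique solution $u_t=J_ta$, and $Ja=\lim_{t\uparrow T}J_ta$ exists in $L^2(\mathbb R^4;\mathcal K)$. Moreover:

1. $\|Ja\|_{L^2}\le(1+O(\sqrt\lambda))\|a\|$.
2. For $w\in L^2(\mathbb R^4;\mathcal K)$ and finite $r\le T$, the control $a^{w,r}_s=1_{s\le r}\,q_s(w+H_sC_sw)$ satisfies $J_ta^{w,r}=C_tw$ for $t\le r$. The range of $J$ is dense.
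3. $(DP,a)=(\nabla P,Ja)$ for every polynomial $P$ in the fields.

*Proof.* Apply the Cauchy–Schwarz inequality in $s$ at each frequency. Lemma 2.1(3) and (4.1) then give
$$\Big\|\int_r^tc_sH_su_s\,ds\Big\|_{(t)}\lesssim\Big(\int_r^t\lambda_s^2\|u_s\|_{(s)}^2\,ds\Big)^{1/2}\lesssim\sqrt{\lambda_r}\,\sup_{r\le s\le t}\|u_s\|_{(s)}.\tag{4.3}$$
The term $\int_0^tq_sa_s\,ds$ has $\|\cdot\|_{(t)}$-norm $O(\|a\|)$. Its $L^2$-norm is at most $\|a\|$, because $C_t\le1$. For small $\lambda$ this gives existence, uniqueness, convergence and (1).

The first claim of (2) follows by substitution. Since $\|C_rw\|_{(r)}\lesssim\|w\|$, estimate (4.3) gives $\|Ja^{w,r}-C_rw\|_{L^2}\lesssim\sqrt{\lambda_r}\|w\|$. Take $r=T$, or let $r\to\infty$ if $T=\infty$. In either case the closure of the range of $J$ contains the range of $C_T$, which is dense.

For (3), note that $u_t=\int_0^tq_sf_s\,ds$ with $f$ square integrable on bounded time intervals. By Cauchy–Schwarz, the admissible derivatives of $u_t$ are bounded and continuous. Applying $D_h$ to (3.1) shows that $D_h\phi_t$ solves (4.2) with $a=h$. Gronwall's lemma in supremum norms gives $D_h\phi_t=J_th$. The chain rule now proves (3) for $a=h$. Right multiplication by $\mathcal N^e$ and density give the general case. $\square$

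Estimate (4.3) is where asymptotic freedom takes the place of convexity. The coupling $\lambda_t$ is not integrable, but orthogonality of the scales means that only $\int\lambda_t^2\,dt$ appears.

### 4.2 The Schwinger–Dyson Identity

In this subsection $T<\infty$.

**Lemma 4.3 (Symmetry of the Hessian).** Let $0<r\le T$. If $u,v$ are $\mathcal K_r$-valued with finite $\|\cdot\|_{(r)}$-norm, then $[u,H_rv]=[v,H_ru]$.

*Proof.* For $r=T$ this follows from the formula
$$H_Tu=g_T(\phi_T^2u+\phi_Tu\phi_T+u\phi_T^2)+m_Tu .$$

Let $h$ be supported in $[0,r]\times\mathbb R^4$ and let $t\ge r$. Applying $D_h$ to $Y_t=E_tY_T$ gives $H_tJ_th=E_t(H_TJ_Th)$. By right multiplication and density, this holds for every $\mathcal K_r$-valued control supported in $[0,r]$. If $u_t,v_t$ solve (4.2) for two such controls, it follows that
$$[u_T,H_Tv_T]=[u_r,H_rv_r]-\int_r^T[c_tH_tu_t,H_tv_t]\,dt .$$
The left side and the integral are symmetric in $u$ and $v$. Hence so is $[u_r,H_rv_r]$. By Proposition 4.2(2), $u_r$ and $v_r$ can be any elements of $C_rL^2(\mathbb R^4;\mathcal K_r)$. This space is dense for $\|\cdot\|_{(r)}$. $\square$

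**Theorem 4.4 (Free Gibbs Property).** The field $\phi=\phi_T$ satisfies (1.1).

*Proof.* Lemmas 4.1 and 4.3 give $\sigma V_s^k=q_sH_sk$. That is, $Y_t(k)=\delta(1_{s\le t}\,q_sH_sk)$. For Schwartz $w$ we obtain
$$\xi(w)=\phi(w)+Y_T(C_Tw)=X_T(w)+\int_0^T(Y_T-Y_t)(c_tw)\,dt=\delta(a^{w,T}).$$
By Proposition 4.2,
$$\tau(P\,\xi(w))=(DP,a^{w,T})=(\nabla P,C_Tw).$$
Take $P=\phi(x_1)\cdots\phi(x_n)$ and let $w$ tend to the Dirac mass at $x$. $\square$

## 5 Osterwalder–Schrader Properties

### 5.1 Reflection Positivity

Let $T<\infty$, $\phi=\phi_T$ and $\Sigma=\{x^0=0\}$. We write $\theta$ for the reflection in $\Sigma$, for its actions on $\mathfrak h$ and $\mathcal N$, and for the diagonal actions on tensor products. The words *even* and *odd* now refer to $\theta$. A control $a\in\mathfrak h\otimes\mathcal K$ is *tangent* if $Ja$ vanishes on $\Sigma$.

Let $\mathcal Q$ be the algebra of finite sums
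$$Q=\sum_n\int\phi(x_1)\cdots\phi(x_n)\,d\nu_n,$$
where the $\nu_n$ are finite complex measures. Let $\mathcal Q_+$ be the subalgebra in which all the $x_j$ lie in $\{x^0\ge0\}$.

**Lemma 5.1 (Half-Space Decomposition).** For each $Q\in\mathcal Q_+$ there is $Q_0\in L^2(\mathcal N)$ such that
$$\langle\theta Q,Q\rangle=\langle\theta Q_0,Q_0\rangle,$$
and $\tau(Q_0\,\delta(a))=0$ for every tangent $a$ in the domain of $\delta$.

*Proof.* For $x^0\ge0$, let $w_x$ be the Dirac mass at $x$ minus the harmonic measure of $A$ on $\Sigma$ seen from $x$. The harmonic measure has mass at most one. Put $C^+(x,\cdot)=C_Tw_x$. Because $\rho_T$ acts only on the spatial variables,
$$C^+(x,x')=\begin{cases}C_T(x-x')-C_T(x-\theta x'),&x'^0\ge0,\\0,&x'^0\le0.\end{cases}$$
Extend $C^+$ by zero to $x^0<0$. Then $\xi(w_x)=\phi(w_x)+Y_T(C^+(x,\cdot))$ belongs to $\mathcal Q_+$.

Abbreviate $\phi_j=\phi(x_j)$. Define $\mathcal L\colon\mathcal Q_+\to\mathcal Q_+$ by integrating the formula
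$$\mathcal L(\phi_1\cdots\phi_n)=\sum_j\phi_1\cdots\phi_{j-1}\,\xi(w_{x_j})\,\phi_{j+1}\cdots\phi_n-2\sum_{i<j}C^+(x_i,x_j)\,\tau(\phi_{i+1}\cdots\phi_{j-1})\,\phi_1\cdots\phi_{i-1}\phi_{j+1}\cdots\phi_n .$$
By (1.1), traciality and the Leibniz rule, for $P\in\mathcal Q$ and $Q\in\mathcal Q_+$,
$$\langle P,\mathcal LQ\rangle=\iint C^+(x,x')\,\big\langle\nabla P(dx),\nabla Q(dx')\big\rangle_{\mathcal K}.\tag{5.1}$$
So $\mathcal L$ is a well-defined non-negative symmetric operator in the $L^2$-closure $\mathcal H_+$ of $\mathcal Q_+$. The right side of (5.1) vanishes for $P\in\theta\mathcal Q_+$. Hence the range of $\mathcal L$ is orthogonal to $\theta\mathcal H_+$.

Measure the size of $Q$ by $\sum_nR_T^n\|\nu_n\|$, where $R_T=1+2\sup_x\|\phi(x)\|$. On elements of degree at most $n$, the operator $\mathcal L$ raises the degree by at most two. It multiplies the size by at most $K_Tn$ for some finite $K_T$, because the sum over $j-i$ is geometric. Hence
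$$\|\mathcal L^kQ\|_2\le K_Q\,K_T^k\,n(n+2)\cdots(n+2k-2).$$
Every element of $\mathcal Q_+$ is thus an analytic vector. By Nelson's theorem [Ne], $\mathcal L$ is essentially self-adjoint.

Let $Q_0$ be the projection of $Q$ onto $\ker\overline{\mathcal L}$. Then $Q-Q_0$ lies in the closure of the range of $\mathcal L$, so it is orthogonal to $\theta\mathcal H_+$. This proves the first claim.

There are $P_k\in\mathcal Q_+$ with $P_k\to Q_0$ and $\langle P_k,\mathcal LP_k\rangle\to0$. Let $a$ be tangent and $u=Ja$. Since $u=\int_0^Tq_sf_s\,ds$ with $f$ square integrable, we have $\|C_T^{-1/2}u\|_{L^2}\le\|f\|<\infty$. For $x^0,x'^0\ge0$,
$$u(x)=\int u\,dw_x=\int C_T^{1/2}w_x\cdot C_T^{-1/2}u,\qquad\int C_T^{1/2}w_x\cdot C_T^{1/2}w_{x'}=C^+(x,x').$$
Proposition 4.2(3), the Cauchy–Schwarz inequality and (5.1) now give
$$|\tau(P_k\,\delta(a))|=|(\nabla P_k,u)|\le\langle P_k,\mathcal LP_k\rangle^{1/2}\,\|C_T^{-1/2}u\|_{L^2}\longrightarrow0 .\qquad\square$$

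It remains to show that $Q_0$ is even. For $\lambda=0$, every control that is odd in the space variable is tangent. The next lemma shows that this is almost true for small $\lambda$, uniformly in $T$.

Write $\mathfrak h=\mathfrak h_+\oplus\mathfrak h_-$ for the decomposition into even and odd functions. Call a Hilbert space $\mathcal K'$ *stable* if it is continuously embedded in $\mathcal K$, and left and right multiplication by each $b\in\mathcal A$ have norm at most $\|b\|_{\mathcal A}$ on it. The proof of (4.1) applies to $\mathcal K'$-valued functions, with the same constant.

**Lemma 5.2 (Tangent Correction).** Let $\mathcal K'$ be stable and $h\in\mathfrak h_-\otimes\mathcal K'$. There is $h^\sharp\in\mathfrak h\otimes\mathcal K'$ such that $h+h^\sharp$ is tangent and
$$\|h^\sharp\|\lesssim\lambda\|h\|,$$
uniformly in $\mathcal K'$. If $\theta h=-h$, then $\theta h^\sharp=-h^\sharp$.

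*Proof.* Let $\Pi_t$ be the orthogonal projection of $L^2(\mathbb R^4)$ whose kernel is $\{f:q_tf|_\Sigma=0\}$. This kernel contains the odd functions. Solve the linear equation
$$\dot u_t=q_th_t-q_t(1-\Pi_t)q_tH_tu_t,\qquad u_0=0,$$
whose coefficients are bounded in the norms $\|\cdot\|_{(t)}$. Put $h^\sharp_t=1_{t\le T}\,\Pi_tq_tH_tu_t$. Then $u_t=J_t(h+h^\sharp)$, and $\dot u_t$ vanishes on $\Sigma$. So $h+h^\sharp$ is tangent. The construction commutes with $\theta$, which gives the last assertion.

To estimate $h^\sharp$, let $\omega_t(x)=e^{-e^t|x^0|/10}$. We first claim that
$$\|\Pi_tq_tf\|_{L^2}\lesssim e^{-t}\|\omega_tf\|_{L^2}.\tag{5.2}$$
Take the Fourier transform in $\vec x$. At momentum $\vec p$, the operator $\Pi_t$ is the projection onto $q_t(\cdot,\vec p)$, whose squared norm is $c_t(0,\vec p)$. Positive definiteness gives $|c_t(x^0,\vec p)|\le c_t(0,\vec p)$. Therefore
$$\|(\Pi_tq_tf)(\cdot,\vec p)\|^2=\frac{\big\|\int c_t(x^0,\vec p)f(x^0,\vec p)\,dx^0\big\|^2}{c_t(0,\vec p)}\le\|\omega_tf(\cdot,\vec p)\|^2\int|c_t(x^0,\vec p)|\,\omega_t^{-2}\,dx^0 .$$
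The last integral is $O(e^{-2t})$ by Lemma 2.1(1), and (5.2) follows.

Now define
$$\|u\|_{\Sigma,t}=\sum_\alpha e^{-|\alpha|t}\|\omega_t\partial^\alpha u\|_{L^2},\qquad n_t=e^t\|u_t\|_{\Sigma,t}.$$
The weighted form of (4.1) gives $\|\omega_tH_tu_t\|_{L^2}\lesssim\lambda e^tn_t$. By (5.2),
$$\|h^\sharp_t\|\lesssim\lambda n_t .$$
Since $\dot u_s=q_s(h_s+h_s^\sharp)-c_sH_su_s$, Lemma 2.1(1) gives
$$e^{-|\alpha|s}\|\omega_s\partial^\alpha\dot u_s\|_{L^2}\lesssim\eta_s:=e^{-s}\big(\|h_s\|+\lambda n_s\big).\tag{5.3}$$
This holds for $|\alpha|\le4$ if $s\le T-1$, and for $\alpha=0$ otherwise.

We next claim that
$$\|\dot u_s\|_{\Sigma,t}\lesssim e^{-3(t-s)/2}\,\eta_s\qquad(s\le t\le T).\tag{5.4}$$
For $t\le s+1$ this is (5.3). Otherwise $s\le T-1$. The Sobolev inequality in $x^0$, on intervals of length $e^{-s}$, gives for $|\alpha|\le3$
$$\|\partial^\alpha\dot u_s(x^0,\cdot)\|_{L^2(\mathbb R^3)}\lesssim e^{(|\alpha|+1/2)s}\,\omega_s^{-1}\eta_s .$$
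As $\dot u_s$ vanishes on $\Sigma$, we also have
$$\|\dot u_s(x^0,\cdot)\|_{L^2(\mathbb R^3)}\lesssim|x^0|\,e^{3s/2}\omega_s^{-1}\eta_s .$$
Use the first bound for $\alpha\ne0$ and the second for $\alpha=0$. Squaring and integrating against $\omega_t^2$ gives (5.4).

Integrating (5.4) in $s$, we obtain
$$n_t\lesssim\int_0^te^{-(t-s)/2}\big(\|h_s\|+\lambda n_s\big)\,ds .$$
For small $\lambda$, Young's inequality gives $\|n\|_{L^2[0,T]}\lesssim\|h\|$. This proves the lemma. $\square$

**Theorem 5.3 (Reflection Positivity).** Let $T\in[2,\infty]$. If $Q$ is a polynomial in fields $\Phi^T(f)$ with $\operatorname{supp}f\subset\{x^0\ge0\}$, then $\tau(\theta(Q)^*Q)\ge0$.

*Proof.* By Theorem 3.2 we may assume that $T<\infty$. By Lemma 5.1 it suffices to prove that $Q_0$ is even.

For a word $w=w_1\cdots w_n$ in the letters $\pm$, let $\mathcal F_w=\mathfrak h_{w_1}\otimes\dots\otimes\mathfrak h_{w_n}$. The odd part of $L^2(\mathcal N)$ is the sum of the $\mathcal F_w$ over *odd words*, those with an odd number of minus signs. We must show that
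$$M=\sup\big\{|\tau(Q_0b)|:\ w\text{ odd},\ b\in\mathcal F_w,\ \|b\|_2\le1\big\}$$
vanishes. Note that $M\le\|Q_0\|_2<\infty$.

Decompose $\mathcal K=\bigoplus_{\mathbf v}\mathcal K_{\mathbf v}$, where $\mathbf v=(v,v')$ is a pair of words and $\mathcal K_{\mathbf v}=\mathcal F_v\otimes\mathcal F_{v'}$. Call two pairs adjacent if they differ by adding or deleting one letter at the start of $v$ or at the end of $v'$. Each pair has at most six neighbours. By (2.1), $\delta$ is isometric on each $\mathfrak h\otimes\mathcal K_{\mathbf v}$.

Fix an odd word $w$ and a unit vector $b\in\mathcal F_w$. Cut $w$ at its first minus sign. By (2.1) we can write $b=\delta(h)$, where $h\in\mathfrak h_-\otimes\mathcal K_{\mathbf w}$ is a unit vector for a single pair $\mathbf w$, and $\theta h=-h$.

Let $d(\mathbf v)$ be the graph distance from $\mathbf v$ to $\mathbf w$. Define $\mathcal K'$ by the norm
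$$\|u\|_{\mathcal K'}^2=\sum_{\mathbf v}12^{2d(\mathbf v)}\|u_{\mathbf v}\|^2 .$$
We check that $\mathcal K'$ is stable. Multiplication by an element $b'$ of the $n$th chaos is a combination of products of $n$ creation and annihilation operators. It therefore changes $d$ by at most $n$. Split it into $2n+1$ pieces according to the change in $d$. Each piece has norm at most $\|b'\|$ on $\mathcal K$. So the norm of this multiplication on $\mathcal K'$ is at most
$$(2n+1)\,12^n\,(n+1)\|b'\|_2\le\|b'\|_{\mathcal A}.$$

Lemma 5.2 now gives an odd $h^\sharp$ such that $h+h^\sharp$ is tangent and $\|h^\sharp_{\mathbf v}\|\lesssim\lambda\,12^{-d(\mathbf v)}$. At most $6^d$ pairs lie at distance $d$ from $\mathbf w$. Hence
$$\sum_{\mathbf v}\|h^\sharp_{\mathbf v}\|\lesssim\lambda,$$
uniformly in $w$. In particular $h^\sharp$ lies in the domain of $\delta$.

Each $h^\sharp_{\mathbf v}$ is odd, so its $\mathfrak h$-factor has a definite parity. Thus $\delta(h^\sharp_{\mathbf v})$ belongs to $\mathcal F_{w'}$ for a single odd word $w'$. By Lemma 5.1,
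$$|\tau(Q_0b)|=|\tau(Q_0\,\delta(h^\sharp))|\le M\sum_{\mathbf v}\|h^\sharp_{\mathbf v}\|\lesssim\lambda M .$$
For small $\lambda$ this gives $M\le M/2$. Hence $M=0$, and $\langle\theta Q,Q\rangle=\|Q_0\|_2^2\ge0$. $\square$

### 5.2 Mass Gap

For the rest of this section $T=\infty$.

**Theorem 5.4 (Exponential Clustering).** Let $P,Q$ be polynomials in fields $\Phi(f)$ with $f\in C_c^\infty$, and let $Q_x$ be the translate of $Q$ by $x$. Then
$$|\tau(PQ_x)-\tau(P)\tau(Q)|\le K_{P,Q}\,e^{-|x|/10}.$$

*Proof.* Let $\Omega$ be multiplication by $e^{\min(|y|,j)/10}$ on $\mathfrak h$. All estimates below are uniform in $j$. Put
$$n_t=\max_\alpha\sup_xe^{-(1+|\alpha|)t-|x|/10}\|\Omega D\partial^\alpha\phi_t(x)\|,$$
which is a bounded function of $t$ for each $j$. As in Lemma 2.1(1), the kernel $q_t=e^ts_t^2Ae^{-s_tA/2}$ satisfies $|\partial^\alpha q_t(x)|\lesssim e^{(3+|\alpha|)t}e^{-e^t|x|/2}$. Apply $\Omega D$ to (3.1) and use the weighted supremum form of (4.1). This gives
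$$n_t\lesssim1+\lambda\int_0^te^{-(t-s)}n_s\,ds .$$
Hence $n_t\lesssim1$, and $\|\Omega DY_t(x)\|\lesssim e^{3t+|x|/10}$.

For $f\in C_c^\infty$, the explicit formulas for $c_t$ and $q_t$ give
$$\|e^{|x|/10}c_tf\|_{L^1}\le K_fe^{-6t},\qquad\|e^{|x|/10}q_tf\|_{L^2}\le K_fe^{-3t}.$$
Insert these bounds in (3.3) and let $j\to\infty$. We find that $e^{|y|/10}D\Phi(f)\in\mathfrak h\otimes\mathcal K$. By the Leibniz rule, the same holds for $DP$ and $DQ$.

The free Clark–Ocone formula [BiS] bounds the covariance by
$$\iint\|D_{t,y}P\|\,\|D_{t,y-x}Q\|\,dt\,dy .$$
The claim follows from $|x|\le|y|+|y-x|$ and the Cauchy–Schwarz inequality. $\square$

By the usual construction [OS], Theorem 5.3 yields a physical Hilbert space with a non-negative Hamiltonian. By Theorem 5.4, its ground state is unique and the rest of its spectrum lies in $[1/10,\infty)$.

### 5.3 Non-Triviality

**Theorem 5.5 (Asymptotic Freedom).** Let $f_1,\dots,f_4$ be real Schwartz functions and let $r\ge0$. With an implicit constant depending only on the $f_i$,
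$$\kappa_4\big(\Phi(f_1^r),\dots,\Phi(f_4^r)\big)=\lambda_r\int\prod_{i=1}^4(e^{-2r}-\Delta)^{-1}f_i\,dx+O(\lambda_r^{3/2}).$$
In particular, for every $\lambda\in(0,\lambda_0]$, the connected four-point function does not vanish identically at non-coincident points.

*Proof.* Lemma 2.1(1) and (2) give $e^{3t}\|c_tf^r\|_{L^1}\le K_fe^{-|t-r|}$. By (3.2),
$$Y_t=-\lambda_tX_t^3+(m_t\mathsf M+z_t\cdot\mathsf Z)[X_t]+O(\lambda_t^{3/2}e^{3t}).$$
Insert this in (3.3) and use $|\lambda_t-\lambda_r|=\beta|t-r|\lambda_t\lambda_r$. We obtain
$$\Phi(f^r)=X_\infty(f^r)+S(h)+\lambda_r\int_0^\infty X_t^3(c_tf^r)\,dt+O(\lambda_r^{3/2}),\qquad\|h\|=O(\lambda_r).$$
Both $X_\infty(f^r)$ and the integral are bounded uniformly in $r$.

Fourth cumulants of a semicircular system vanish. Only one non-crossing pairing connects $X_t(x)^3$ to three semicircular elements, and $\tau(X_t(x)X_\infty(f))=C_tf(x)$. By multilinearity, the cumulant therefore equals, up to $O(\lambda_r^{3/2})$,
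$$\lambda_r\int_0^\infty\!\!\int\sum_ic_tf_i^r\prod_{j\ne i}C_tf_j^r\,dx\,dt=\lambda_r\int\prod_iA^{-1}f_i^r\,dx .$$
Rescaling $x$ gives the formula.

As $r\to\infty$ we have $r\lambda_r\to4\pi^2$, and the integral converges to $\int\prod_i(-\Delta)^{-1}f_i$. This limit is positive for non-zero $f_i\ge0$, which may be chosen with disjoint supports. $\square$

## 6 Noncommutative Inequalities

Let $T\in[2,\infty]$, and let $\mathcal M$ be the von Neumann algebra generated by $\Phi^T$. For $b\ge0$ write $\operatorname{Ent}_\tau(b)=\tau(b\log b)-\tau(b)\log\tau(b)$. We use three known results.

- **(a)** A closable real derivation $\nabla$, defined on a weakly dense unital $*$-subalgebra of $\mathcal M$, gives a semigroup $e^{-t\nabla^*\overline\nabla}$ of trace-symmetric unital completely positive maps [DL, CS].
- **(b)** Biane's theorem [Bi] gives $\operatorname{Ent}_\tau(b^*b)\le2\|Db\|^2$ for $b$ in the domain of $D$.
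- **(c)** For a semigroup as in (a) with Dirichlet form $\mathcal E$, the inequality $\operatorname{Ent}_\tau(b^*b)\le\frac2\kappa\mathcal E(b)$ implies contractivity from $L^p$ to $L^q$ whenever $1<p\le q<\infty$ and $e^{2\kappa t}\ge\frac{q-1}{p-1}$ [OZ].

**Theorem 6.1 (Logarithmic Sobolev Inequality and Hypercontractivity).** The gradient $\nabla$ is well defined and closable on $L^2(\mathcal M)$. Let $\mathcal E(b)=\|\overline\nabla b\|^2$, and let $P_t=e^{-t\nabla^*\overline\nabla}$ be the associated free Langevin semigroup. There is $\kappa=1-O(\sqrt\lambda)$, independent of $T\in[2,\infty]$, such that on the domain of $\mathcal E$
$$\operatorname{Ent}_\tau(b^*b)\le\frac2\kappa\,\mathcal E(b),\qquad\|b-\tau(b)\|_2^2\le\frac1\kappa\,\mathcal E(b).$$
For $1<p\le q<\infty$ and $e^{2\kappa t}\ge\frac{q-1}{p-1}$, we have $\|P_t\|_{L^p\to L^q}\le1$.

*Proof.* Let $J^{\mathsf t}$ be the transpose of $J$ for the pairing $(\cdot,\cdot)$. By Proposition 4.2, $J^{\mathsf t}$ is injective, its norm is at most $\kappa^{-1/2}:=1+O(\sqrt\lambda)$, and
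$$Db=J^{\mathsf t}\nabla b$$
for every polynomial $b$ in the fields.

Suppose that polynomials $b_k$ tend to $0$ in $L^2$ and that $\nabla b_k\to u$. Then $Db_k\to J^{\mathsf t}u$. Since $D$ is closed, $J^{\mathsf t}u=0$, and hence $u=0$. So $\nabla$ is well defined and closable.

Passing to the closure, the domain of $\mathcal E$ is contained in that of $D$, and $\|Db\|^2\le\kappa^{-1}\mathcal E(b)$. The two inequalities now follow from (b) and from the spectral gap of the number operator. Hypercontractivity follows from (a) and (c). $\square$
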